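\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\noi}{\noindent}
\newcommand{\qed}{\nopagebreak\hspace*{\fill}\rule{1ex}{1.4ex}\par\medskip}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\al}{\alpha}
\newcommand{\ab}{\bar\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{The phase transition of one-sided\\ branching-annihilating random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
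\maketitle

\begin{abstract}\noi
Weak branching turns the scaling limit of coalescing random walks from the
Brownian web into the Brownian net. If the walks annihilate and branching
preserves parity, one expects instead a phase transition at a positive
branching rate, in the so-called parity conservation universality class. We
determine this transition exactly for the interfaces of the one-sided
rebellious voter model. These jump at rate $\al$ and produce two offspring at
rate $1-\al$. We prove that the critical point is $1/2$, that a pair of
adjacent particles survives with probability $0\vee\frac{1-2\al}{1-\al}$, and
that the system started from one particle spends a fraction
$0\vee\frac{2\al-1}{\al}$ of its time in one-particle states. These formulas
were conjectured by Swart and Vrbensk\'y \cite{SV10}. In particular, the order
parameter exponent equals one. For every $\al>1/2$, we also prove convergence
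to the Brownian web in finite dimensional distributions and find the
asymptotics of the density. The proofs rest on an explicit square root of the
generator.
\end{abstract}

{\setlength{\parskip}{-2pt}\tableofcontents}

\section{Introduction and results}

\subsection{Introduction}

Coalescing random walks on $\Z$, started from all points in space and time,
converge under diffusive scaling to the Brownian web \cite{A79,TW98,FINR04}.
This limit is unstable under branching. To keep a diffusive limit one has to
send the branching rate to zero, and the result is the Brownian net of Sun and
Swart \cite{SS08} and Newman, Ravishankar and Schertzer \cite{NRS10}. The
classification of its special points by Schertzer, Sun and Swart \cite{SSS09}
describes how the branching events show up in the continuum. See
\cite{SSS17,SSY24} for the universality of these objects.

Counting coalescing walks modulo two gives annihilating walks, which are the
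interfaces of the voter model. A local perturbation of the voter model can
create interfaces only in pairs. The natural counterpart of the discrete net is
therefore a system of annihilating walks in which one particle may turn into
three. Here the predicted picture is quite different from that of the net. In
one dimension, branching should be invisible on large scales up to a positive
critical rate, above which the particles persist \cite{CT98}. The transition
was first observed in \cite{GKT84,TT92}. It defines the {\em parity
conservation} universality class, one of the main classes of transitions into
an absorbing state besides directed percolation \cite{H00}. Its critical
exponents have been studied mostly by numerical methods. For the order
parameter exponent $\beta$, the values $13/14$ \cite{J94}, $1$ \cite{IT98}, and
about $0.92$ \cite{H00} have been put forward.

Much less has been proved. Sudbury \cite{Su90} analysed a model of this kind
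that is solvable in a certain sense, but has no transition at a nontrivial
parameter value. Motivated by the competition model of Neuhauser and Pacala
\cite{NP99}, Sturm and Swart \cite{StS08} introduced the rebellious voter model
and proved that it survives when branching is strong enough. Swart \cite{Sw13}
showed that a strong form of interface tightness implies extinction. He
recorded it as an open problem to prove either property, for these models, at
any positive branching rate. A basic obstacle is that the systems are monotone
neither in the initial state nor in any evident way in the parameter.

In a numerical study, Swart and Vrbensk\'y \cite{SV10} found that a one-sided
version of the rebellious voter model seems to have critical point exactly
$1/2$. Moreover, its two order parameters seemed to be given by linear
fractional functions. No explanation was offered for this. In this paper we
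prove both formulas. We also show that the mean number of descendants of a
pair stays of order one at criticality, in a time-averaged sense, and that the
Brownian web is the scaling limit in the whole subcritical phase. We know of no
earlier rigorous determination of a nontrivial critical point, or of the
exponent $\beta$, for a model in this class.

Our main observation is that the generator is a multiple of the square of an
operator that adds or removes a {\em single} particle, with alternating signs.
This operator commutes with the dynamics. It therefore relates systems with an
even number of particles to systems with an odd number. In the language of
physics it is a supercharge. The signs are those of the Jordan--Wigner
transformation, and quantum Hamiltonians built from squares of sums of fermion
trilinears appear in the work of O'Brien and Fendley \cite{OF18} and Fendley
\cite{F19}, which suggested the form of our operator. No knowledge of that
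literature is needed below.

We next define the model, and then state our results.

\subsection{The model and its dual}\label{S:model}

Fix $0<\al<1$ and write $\ab:=1-\al$. A configuration is a set $A\subset\Z$ of
occupied sites, and $\sd$ denotes symmetric difference. Attach to each
$i\in\Z$ independent Poisson processes of {\em hop marks}, with rate $\al$, and
{\em branch marks}, with rate $\ab$. A mark at an empty site has no effect. If
$i\in A$, then
\begin{equation}\label{dyn}
\begin{aligned}
A&\mapsto A\sd\{i,i+1\}&&\text{at a hop mark at }i,\\
A&\mapsto A\sd\{i+1,i+2\}&&\text{at a branch mark at }i.
\end{aligned}
\end{equation}
Thus a particle either jumps one step to the right or places two offspring on
its right, and two particles on the same site annihilate. Let $Y^A_t$ be the
process started in $A$. We abbreviate $Y^i:=Y^{\{i\}}$ and
$Y^{01}:=Y^{\{0,1\}}$. The maps in (\ref{dyn}) are linear modulo two, so
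\begin{equation}\label{lin}
Y^{A\sd B}_t=Y^A_t\sd Y^B_t .
\end{equation}
We call a finite set {\em even} or {\em odd} according to its cardinality. The
dynamics preserve this parity.

For $x\subset\Z$, which we identify with its indicator function, put
$\nabla x:=\{i:x(i)\neq x(i+1)\}$. The {\em one-sided rebellious voter model}
$X^x_t$ is built from the same marks. If $i\in\nabla x$, then a hop mark at $i$
flips $x(i+1)$, and a branch mark at $i$ flips $x(i+2)$. So site $j$ flips at
rate
\[
\al1_{\{x(j-1)\neq x(j)\}}+\ab1_{\{x(j-2)\neq x(j-1)\}},
\]
and $\nabla X^x_t=Y^{\nabla x}_t$. One says that $X$ exhibits {\em coexistence}
if it has an invariant law that gives no mass to $\emptyset$ and $\Z$.

The transposes of the maps in (\ref{dyn}) add $x(i)+x(i+1)$, resp.\
$x(i+1)+x(i+2)$, to $x(i)$ modulo two. These are the mirror images of the maps
that define $X$. Reading the marks backward in time therefore gives the
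cancellative duality \cite{G79,SV10}
\begin{equation}\label{dual}
\P\big[|Y^A_t\cap(-x)|\text{ is odd}\big]
=\P\big[|A\cap(-X^x_t)|\text{ is odd}\big]
\qquad(A\subset\Z,\ x\text{ finite}).
\end{equation}

The {\em shape} of an odd set is its class modulo translations. The shape of
$Y_t$ is a Markov chain on a countable space, which we call the {\em shape
chain}. It is irreducible. Indeed, repeated hops of the left-most particle
reduce any odd set to its right-most point. Conversely, branchings of the
right-most particle turn one particle into any odd number of consecutive
particles, which can then be spread out by hops. Following \cite{CD95},
positive recurrence of the shape chain is called {\em interface tightness}.

\subsection{The phase diagram}

We will be concerned with the functions
\[
\rho_t:=\P[Y^{01}_t\neq\emptyset]=\P[X^{\{0\}}_t\neq\emptyset]
\qquad\text{and}\qquad
\chi_t:=\P[|Y^0_t|=1].
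\]
Our first main result relates them at all times and identifies their limits.

\begin{theorem}\label{T:exact}{\bf[Exact order parameters]}\\
For each $0<\al<1$ and $t\geq0$,
\begin{equation}\label{balance}
\al(1-\chi_t)=(1-\al)(1-\rho_t).
\end{equation}
The limits $\rho:=\lim_{t\to\infty}\rho_t$ and $\chi:=\lim_{t\to\infty}\chi_t$
are given by
\begin{equation}\label{exact}
\rho=0\vee\frac{1-2\al}{1-\al}
\qquad\text{and}\qquad
\chi=0\vee\frac{2\al-1}{\al}.
\end{equation}
\end{theorem}

Formula (\ref{exact}) is the conjecture of \cite{SV10}. It leads to the
following description of the phases.

\begin{theorem}\label{T:phase}{\bf[Phase diagram]}
\begin{itemize}
\item[\rm(a)] If $\al<1/2$, then $Y$, started in product measure with density
$1/2$, converges in law to an invariant law with density
$(1-2\al)/(2-2\al)$. Moreover, $X$ exhibits coexistence.
\item[\rm(b)] If $\al\geq1/2$, then $\sup_{A,i}\P[i\in Y^A_t]\to0$ as
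$t\to\infty$, and $Y^A$ dies out a.s.\ for each even $A$. Moreover, $X$ does
not exhibit coexistence.
\item[\rm(c)] The shape chain is positive recurrent if and only if $\al>1/2$.
It is null recurrent for $\al=1/2$.
\end{itemize}
\end{theorem}

For $\al>1/2$, let $\hat Y$ be a random odd set whose shape has the invariant
law of the shape chain, and put $m:=\E|\hat Y|$.

\begin{theorem}\label{T:number}{\bf[Number of particles]}
\begin{itemize}
\item[\rm(a)] If $\al=1/2$, then
\begin{equation}\label{eta}
1\leq\frac1t\int_0^t\E|Y^{01}_s|\,\di s\leq4\qquad(t>0),
\end{equation}
and $\liminf_{t\to\infty}\sqrt t\,\rho_t>0$.
\item[\rm(b)] If $\al>1/2$, then there is a constant $v\in[\al,3-2\al]$ such
that $t^{-1}\min Y^0_t$ and $t^{-1}\max Y^0_t$ tend to $v$ in probability, and
\begin{equation}\label{mean}
m=\frac{v}{2\al-1}.
\end{equation}
\end{itemize}
\end{theorem}

\noi
{\bf Remark} By Theorems~\ref{T:exact} and \ref{T:phase}, the transition is
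continuous, and both the survival probability and the equilibrium density
vanish linearly at the critical point. Thus $\beta=1$. The exponent $\eta$ is
defined by $\E|Y^{01}_t|\approx t^\eta$ at criticality, and (\ref{eta}) says
that $\eta=0$ in the Ces\`aro sense. This agrees with simulations of other
models in the class \cite{J94,P13}. Since $1/2\leq v\leq2$, formula
(\ref{mean}) shows that the mean size of the interface diverges with exponent
one.

\subsection{The subcritical scaling limit}

In the Brownian web, there starts at each deterministic space-time point
$z\in\R^2$ an a.s.\ unique path $\pi_z$. Finitely many such paths are
distributed as coalescing standard Brownian motions \cite{FINR04}. In our
model, the role of a path is played by the cluster of descendants of one
particle. We build all clusters from the same marks, which we extend to
negative times.

\begin{theorem}\label{T:web}{\bf[Convergence to the Brownian web]}\\
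Let $\al>1/2$. There exists a $\sigma\in(0,\infty)$ with the following
property. For $k=1,\ldots,n$, let $(i^N_k,s^N_k)\in\Z\times\R$ satisfy
\[
\Big(\frac{i^N_k-vs^N_k}{\sigma\sqrt N},\frac{s^N_k}{N}\Big)
\underset{N\to\infty}{\longrightarrow}z_k=(x_k,s_k),
\]
and let $Y^{N,k}$ be the process started at time $s^N_k$ with one particle at
$i^N_k$. Then
\[
\frac{Y^{N,k}_{Nt}-vNt}{\sigma\sqrt N}\Longrightarrow\{\pi_{z_k}(t)\}
\quad(t>s_k),\qquad
1_{\{Y^{N,k}_{Nt}=Y^{N,l}_{Nt}\}}\Longrightarrow
1_{\{\pi_{z_k}(t)=\pi_{z_l}(t)\}}\quad(t>s_k\vee s_l),
\]
jointly for all $k,l$ and finitely many $t$. Here sets are compared in the
Hausdorff metric.
\end{theorem}

By (\ref{lin}), it follows that $Y$, started with a fixed number of particles,
converges in the same sense to annihilating Brownian motions. Note that the
branching rate is not sent to zero.

\begin{theorem}\label{T:decay}{\bf[Subcritical decay]}\\
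If $\al>1/2$, then, as $t\to\infty$,
\begin{equation}\label{decay}
\rho_t\sim\frac{m}{\sigma\sqrt{\pi t}}
\qquad\text{and}\qquad
\frac{\chi_t}{\chi}-1\sim\frac{\xi}{\sigma\sqrt{\pi t}},
\quad\text{where}\quad\xi:=\frac{(1-\al)v}{(2\al-1)^2}.
\end{equation}
\end{theorem}

\noi
{\bf Remark} The process started in product measure with density $1/2$ has
density $\rho_t/2$ at time $t$, so (\ref{decay}) also gives the asymptotics of
that density. The second formula compares the diffusive length $\sigma\sqrt t$
with $\xi$. If one takes $\xi$ as the definition of the correlation length,
then its exponent is $\nu_\perp=2$. We do not prove that other definitions give
the same value.

\subsection{Outline and open problems}

In Section~\ref{S:root}, we construct the square root $Q$ of the generator and
show that it commutes with the semigroup. In Section~\ref{S:phase}, we apply
this to three test functions. The first gives (\ref{balance}). The second shows
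that survival and interface tightness exclude each other, which together with
(\ref{balance}) proves Theorem~\ref{T:exact}. The third gives an identity for
particle numbers. In Section~\ref{S:sub}, we use the finiteness of $m$ to build
two martingales, from which we derive Theorems~\ref{T:web} and \ref{T:decay}.

Several questions remain open. We do not determine the rate of decay of
$\rho_t$ at $\al=1/2$, for which simulations of related models suggest an
exponent close to $0.287$ \cite{P13}. We do not prove that the shape chain is
transient for $\al<1/2$. Theorem~\ref{T:web} does not include tightness in the
path topology of \cite{FINR04}. Our identities use the one-sidedness of the
dynamics. They do not apply to the two-sided rebellious voter model, whose
critical point is estimated in \cite{SV10} to be about $0.510$, and it remains
a conjecture that the exponents are universal. Finally, one would like to
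construct a scaling limit near $\al=1/2$. This would be a parity preserving
analogue of the Brownian net, and one could ask for its special points in the
sense of \cite{SSS09}.

\subsection{List of global notations}

\begin{tabular}{r@{\ \ }l}
$\ab$\;: & the branching rate $1-\al$.\\
$Y^A,X^x$\;: & the particle system and the voter model, see
Section~\ref{S:model}.\\
$\rho_t,\chi_t$\;: & $\P[Y^{01}_t\neq\emptyset]$ and $\P[|Y^0_t|=1]$, with
limits $\rho,\chi$.\\
$G,P_t$\;: & the generator and semigroup of $Y$ on finite sets.\\
$Q$\;: & the operator in (\ref{Qdef}).\\
$c(A)$\;: & the centre of an odd set, see (\ref{centre}).\\
$\hat Y,m,v$\;: & the equilibrium interface, its mean size, and its speed.\\
$d(A,B)$\;: & the distance defined before Lemma~\ref{L:dual}.\\
$C$\;: & a finite constant that may depend on $\al$ and change from line to
line.
\end{tabular}

\section{A square root of the generator}\label{S:root}

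\subsection{The algebraic identity}

In this section all configurations are finite, and operators act on real
functions of a finite set. Put $n_if(A):=1_{\{i\in A\}}f(A)$ and
$F_if(A):=f(A\sd\{i,i+1\})$. The generator of $Y$ is
\[
G=\sum_{i\in\Z}n_i\big(\al F_i+\ab F_{i+1}-1\big).
\]
For $A=\{a_1<\cdots<a_n\}$, we define
\begin{equation}\label{Qdef}
Qf(A):=\sum_{k=1}^n(-1)^{k-1}
\Big(\al f\big(A\sd\{a_k\}\big)-\ab f\big(A\sd\{a_k+1\}\big)\Big).
\end{equation}
In particular, $Qf(\emptyset)=0$ and
\begin{equation}\label{Qzero}
Qf(\{0\})=\al f(\emptyset)-\ab f(\{0,1\}).
\end{equation}

\begin{proposition}\label{P:root}{\bf[Square root]}\\
One has $Q^2=-\ab\,G$. In particular, $QG=GQ$.
\end{proposition}
{\bf Proof} Define $\ga_if(A):=(-1)^{|A\cap(-\infty,i)|}f(A\sd\{i\})$. Directly
from the definitions, for $i\neq j$,
\begin{equation}\label{rules}
\ga_i^2=1,\qquad\ga_i\ga_j=-\ga_j\ga_i,\qquad
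\ga_in_j=n_j\ga_i,\qquad\ga_in_i=(1-n_i)\ga_i .
\end{equation}
In $\ga_i\ga_{i+1}f(A)$, the signs coming from $A\cap(-\infty,i)$ cancel. What
remains is a factor $-1$ if $i\in A\sd\{i\}$, that is, if $i\notin A$. Hence
\begin{equation}\label{flip}
\ga_i\ga_{i+1}=(2n_i-1)F_i .
\end{equation}
For $i=a_k$, the signs in $\ga_if(A)$ and $\ga_{i+1}f(A)$ are $(-1)^{k-1}$ and
$(-1)^k$. Therefore
\[
Q=\sum_iq_i\qquad\text{with}\qquad q_i:=n_i(\al\ga_i+\ab\ga_{i+1}).
\]
For given $A$, only finitely many of the terms $q_iq_jf(A)$ are nonzero. By
(\ref{rules}), $q_i$ and $q_j$ anticommute if $|i-j|\geq2$, so
\begin{equation}\label{Qsq}
Q^2=\sum_i\big(q_i^2+q_iq_{i+1}+q_{i+1}q_i\big).
\end{equation}
Since $n_i\ga_in_i=0$, formulas (\ref{rules}) and (\ref{flip}) give
\begin{equation}\label{term1}
q_i^2=\ab\,n_i\ga_{i+1}(\al\ga_i+\ab\ga_{i+1})=\ab\,n_i(\ab-\al F_i).
\end{equation}
Next, $q_{i+1}$ commutes with $n_i$ and anticommutes with $\ga_i$. It follows
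that
\[
q_iq_{i+1}+q_{i+1}q_i=\ab\,n_i\big(\ga_{i+1}q_{i+1}+q_{i+1}\ga_{i+1}\big).
\]
By (\ref{rules}),
\[
\ga_{i+1}q_{i+1}=(1-n_{i+1})(\al+\ab\ga_{i+1}\ga_{i+2}),\qquad
q_{i+1}\ga_{i+1}=n_{i+1}(\al-\ab\ga_{i+1}\ga_{i+2}).
\]
Their sum is $\al+\ab(1-2n_{i+1})\ga_{i+1}\ga_{i+2}$, which equals
$\al-\ab F_{i+1}$ by (\ref{flip}). Thus
\begin{equation}\label{term2}
q_iq_{i+1}+q_{i+1}q_i=\ab\,n_i(\al-\ab F_{i+1}).
\end{equation}
Inserting (\ref{term1}) and (\ref{term2}) into (\ref{Qsq}), and using
$\al+\ab=1$, we obtain $Q^2=-\ab G$.\qed

\subsection{Commutation with the semigroup}

We start with a bound on the edges of the process.

\begin{lemma}\label{L:edge}{\bf[Motion of the edges]}\\
For each finite nonempty $A$, the process can be coupled to a Poisson process
$(J_t)_{t\geq0}$ with rate $2$ such that
$Y^A_t\subset[\min A,\max A+2J_t]$ for all $t$. Moreover,
\[
\al t\leq\E[\min Y^0_t]\leq\E[\max Y^0_t]\leq(3-2\al)t .
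\]
\end{lemma}
{\bf Proof} The minimum never decreases. For an odd set, it increases by at
least one when the left-most particle hops. The maximum $r$ can increase in
three ways: by one through a hop at $r$, by two through a branching at $r$, and
by one through a branching at $r-1$. The total rate of these events is at most
$2$, and the resulting drift is at most $\al+3\ab=3-2\al$.\qed

Let $\|A\|:=1+\max_{a\in A}|a|$, with $\|\emptyset\|:=1$. We call $f$ {\em
tempered} if $|f(A)|\leq C\|A\|^p$ for some $C$ and $p$. For such $f$, we put
$P_tf(A):=\E f(Y^A_t)$.

\begin{proposition}\label{P:comm}{\bf[Relation between odd and even systems]}\\
For each tempered $f$ and $t\geq0$, one has $P_tQf=QP_tf$. In particular,
\begin{equation}\label{master}
\E\big[Qf(Y^0_t)\big]=\al f(\emptyset)-\ab\,\E\big[f(Y^{01}_t)\big].
\end{equation}
\end{proposition}
{\bf Proof} Since $|A|\leq2\|A\|$, the operators $G$ and $Q$ map tempered
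functions to tempered functions. By Lemma~\ref{L:edge},
$\E[\sup_{s\leq t}\|Y^A_s\|^p]\leq C_{p,t}\|A\|^p$. So $P_s$ also preserves
this class, with bounds that are uniform in $s\leq t$. For tempered $f$, one
has $\frac{\di}{\di s}P_sf=GP_sf=P_sGf$. The first equality follows by
conditioning on the first jump. The second is Dynkin's formula, where the
moment bound allows us to remove the localization.

The functions $QP_{t-s}f$, $0\leq s\leq t$, and their derivatives in $s$ obey a
common polynomial bound. By dominated convergence and
Proposition~\ref{P:root},
\[
\frac{\di}{\di s}P_sQP_{t-s}f=P_s(GQ-QG)P_{t-s}f=0 .
\]
Hence $P_tQf=QP_tf$. Evaluating this at $\{0\}$, and using (\ref{Qzero}) and
the fact that $\emptyset$ is a trap, we get (\ref{master}).\qed

\section{The phase transition}\label{S:phase}

\subsection{The order parameters}

In this section we prove Theorem~\ref{T:exact}. We begin with the identity at
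finite times.\medskip

\noi
{\bf Proof of (\ref{balance})} Let $f(A):=1_{\{A=\emptyset\}}$. The set
$A\sd\{a_k+1\}$ contains $a_k$, so it is never empty. The set $A\sd\{a_k\}$ is
empty if and only if $|A|=1$. Thus $Qf(A)=\al1_{\{|A|=1\}}$, and
(\ref{master}) reads $\al\chi_t=\al-\ab(1-\rho_t)$.\qed

Since $\rho_t$ is nonincreasing, so is $\chi_t$. The limits satisfy
\begin{equation}\label{limbal}
\al\chi-\ab\rho=2\al-1 .
\end{equation}
Note that $\chi_t$ is a return probability of the irreducible shape chain.
Hence $\chi>0$ if and only if that chain is positive recurrent.

\begin{proposition}\label{P:excl}{\bf[Interface tightness excludes survival]}\\
For each $0<\al<1$, one has $\chi\rho=0$.
\end{proposition}
{\bf Proof} For an integer $M\geq1$, let $f_M(B)$ be the indicator of the event
that $|B|=2$ and $\diam B>M$. By (\ref{Qdef}), $Qf_M(A)$ vanishes unless
$|A|=3$ and $\diam A\geq M$, and $|Qf_M|\leq3$. So (\ref{master}) gives
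\begin{equation}\label{twothree}
\ab\,\P\big[|Y^{01}_t|=2,\ \diam Y^{01}_t>M\big]
\leq3\,\P\big[\diam Y^0_t\geq M\big].
\end{equation}

Assume that $\chi>0$ and $\rho>0$. By positive recurrence, the laws of
$\diam Y^0_t$, $t\geq0$, are tight. Choose $K$ such that
$\P[\diam Y^0_t>K]\leq\rho/4$ for all $t$. Recall that
$Y^{01}_t=Y^0_t\sd Y^1_t$. With probability at least $\rho/2$, this set is
nonempty and both $Y^0_t$ and $Y^1_t$ have diameter at most $K$.

An even set of diameter at most $M+2K$ can be removed by hops of its left-most
particle. It therefore dies out within one unit of time with probability at
least some $\de'>0$, depending on $M$ and $K$. Hence
\[
\P\big[Y^{01}_t\neq\emptyset,\ \diam Y^{01}_t\leq M+2K\big]
\leq(\rho_t-\rho_{t+1})/\de'\underset{t\to\infty}{\longrightarrow}0 .
\]
It follows that for large $t$, with probability at least $\rho/3$, the set
$Y^{01}_t$ is the union of two odd sets of diameter at most $K$, at distance
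more than $M$ from each other.

In such a state, at most $K$ hops of left-most particles reduce each of the two
sets to its right-most point. Along the way, the total jump rate is at most
$2K+2$. So with probability at least some $\de>0$, which depends on $K$ but
{\em not on $M$}, exactly these hops take place during the next unit of time.
Applying (\ref{twothree}) at time $t+1$, we find that
\[
\ab\,\de\rho/3\leq3\sup_{s\geq0}\P[\diam Y^0_s\geq M].
\]
As $M\to\infty$, the right-hand side tends to zero, which is a
contradiction.\qed

\noi
{\bf Proof of Theorem~\ref{T:exact}} It remains to prove (\ref{exact}). The
numbers $\al\chi$ and $\ab\rho$ are nonnegative, their product is zero, and by
(\ref{limbal}) their difference is $2\al-1$. So they are the positive and
negative parts of $2\al-1$.\qed

\subsection{Invariant laws}

We collect some standard consequences of linearity and duality. If $A$ and $B$
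are finite and have the same parity, then there is a unique finite $x$ with
$\nabla x=A\sd B$. We put $d(A,B):=|x|$. This is the least number of flips of
pairs $\{j,j+1\}$ that turn $A$ into $B$. For finite $A$ and $x$, we also set
\[
w(A,x):=\big|\{j\in\Z:|(A+j)\cap(-x)|\text{ is odd}\}\big|.
\]
This is invariant under translations of $A$. It satisfies $w(A,\{i\})=|A|$ and
$|w(A,x)-w(A,x')|\leq|A|\,|x\sd x'|$.

\begin{lemma}\label{L:dual}{\bf[Consequences of duality]}
\begin{itemize}
\item[\rm(a)] $\P[i\in Y^A_t]\leq\rho_t$ for all $A\subset\Z$ and $i\in\Z$.
\item[\rm(b)] If $Y_0$ has product law with density $1/2$, then for finite $x$,
\[
\P\big[|Y_t\cap(-x)|\text{ is odd}\big]=\tfrac12\P[X^x_t\neq\emptyset].
\]
\item[\rm(c)] $\E|X^x_t|=\E[w(Y^0_t,x)]$ for finite $x$.
\item[\rm(d)] If $A$ and $B$ are finite and have the same parity, then
\[
\P[Y^A_t\neq Y^B_t]\leq d(A,B)\,\rho_t
\qquad\text{and}\qquad
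\E[d(Y^A_t,Y^B_t)]\leq d(A,B)\,\E|Y^0_t| .
\]
\end{itemize}
\end{lemma}
{\bf Proof} Part~(a) is (\ref{dual}) with $x=\{-i\}$. Part~(b) follows from
(\ref{dual}), since $Y_0$ has an odd intersection with a given finite nonempty
set with probability $1/2$. For part~(c), sum (\ref{dual}) over $A=\{j\}$,
$j\in\Z$. For part~(d), let $\nabla x=A\sd B$. Then
$d(Y^A_t,Y^B_t)=|X^x_t|$, and $X^x_t$ is the symmetric difference of the sets
$X^{\{i\}}_t$ with $i\in x$. Now use a union bound and part~(c).\qed

\noi
{\bf Proof of Theorem~\ref{T:phase}~(a) and (b)} Start $X$ in product measure
with density $1/2$. Then $Y_0=\nabla X_0$ has the same law. The probabilities
in Lemma~\ref{L:dual}~(b) determine the law of $Y_t$, and they converge as
$t\to\infty$. So $Y_t$ converges in law, and the limit has density $\rho/2$.
The law of $X_t$ is invariant under flipping all sites, so it converges as
well. Both limits are invariant, by the Feller property. If $\al<1/2$, then
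$\rho>0$, so the limit for $X$ is not concentrated on the traps $\emptyset$ and
$\Z$. Removing its atoms at these traps and normalizing, we get an invariant
law that shows coexistence.

If $\al\geq1/2$, then $\rho_t\to0$. The claims about $Y$ follow from
Lemma~\ref{L:dual}~(a) and from Lemma~\ref{L:dual}~(d) with $B=\emptyset$. In
particular, $\nabla X=\emptyset$ a.s.\ under each invariant law of $X$.\qed

\subsection{The number of particles}

We define the {\em centre} of an odd set $A=\{a_1<\cdots<a_n\}$ by
\begin{equation}\label{centre}
c(A):=a_1-a_2+\cdots+a_n .
\end{equation}
Then $\min A\leq c(A)\leq\max A$ and $c(A+1)=c(A)+1$. By checking the four
possible states of the sites $j$ and $j+1$, one finds that
\begin{equation}\label{cflip}
c(A\sd\{j,j+1\})-c(A)=(-1)^{|A\cap(-\infty,j]|-1}.
\end{equation}
In particular, $|c(A)-c(B)|\leq d(A,B)$ and $|Gc(A)|\leq|A|$.

\begin{proposition}\label{P:number}{\bf[Particle numbers and velocity]}\\
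For each $0<\al<1$ and $t\geq0$,
\begin{equation}\label{number}
(2\al-1)\,\E|Y^0_t|+\ab\,\E|Y^{01}_t|=\E[Gc(Y^0_t)].
\end{equation}
The integral of (\ref{number}) over $[0,t]$ lies between $\al t$ and
$(3-2\al)t$.
\end{proposition}
{\bf Proof} Let $A=\{a_1<\cdots<a_n\}$ be odd, and put
$u:=\sum_k(-1)^{k-1}1_{\{a_k+1\in A\}}$. By (\ref{cflip}), a hop at $a_k$
changes $c$ by $(-1)^{k-1}$, and a branching at $a_k$ changes it by
$(-1)^{k-1}(1-2\cdot1_{\{a_k+1\in A\}})$. Since $\sum_k(-1)^{k-1}=1$, we get
$Gc(A)=1-2\ab u$. On the other hand, for $f(B):=|B|$,
\[
Qf(A)=\al(n-1)-\ab(n+1-2u)=(2\al-1)n-Gc(A).
\]
Now (\ref{master}) gives (\ref{number}). The integral of the right-hand side
is $\E[c(Y^0_t)]$, which is bounded as claimed by Lemma~\ref{L:edge}.\qed

\noi
{\bf Proof of Theorems~\ref{T:number}~(a) and \ref{T:phase}~(c)} Let
$\al=1/2$. Then Proposition~\ref{P:number} gives (\ref{eta}). In particular,
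\begin{equation}\label{window}
\int_t^{8t}\E|Y^{01}_s|\,\di s\geq8t-4t=4t .
\end{equation}
By the Markov property at time $s/2$ and Lemma~\ref{L:dual}~(a), we have
$\P[i\in Y^{01}_s]\leq\rho_{s/2}^2$. We use this for $0\leq i\leq5s$. By
Lemma~\ref{L:edge}, the expected number of particles at other sites tends to
zero. So
\[
\E|Y^{01}_s|\leq(5s+1)\rho_{s/2}^2+o(1)\qquad(s\to\infty).
\]
Together with (\ref{window}), this yields
$4\leq7(40t+1)\rho_{t/2}^2+o(1)$, which completes the proof of
Theorem~\ref{T:number}~(a).

By (\ref{balance}), $\chi_t=\rho_t$ at $\al=1/2$. Hence
$\int_0^\infty\chi_t\,\di t=\infty$, and the shape chain is recurrent. By
(\ref{exact}), it is positive recurrent if and only if $\al>1/2$.\qed

\begin{lemma}\label{L:strong}{\bf[Strong interface tightness]}\\
Let $\al>1/2$. Then $m<\infty$. For each odd $A$, the variables $|Y^A_t|$,
$t\geq0$, are uniformly integrable. The constant $v:=\E[Gc(\hat Y)]$ lies in
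$[\al,3-2\al]$ and satisfies (\ref{mean}).
\end{lemma}
{\bf Proof} By Proposition~\ref{P:number}, the time averages of $\E|Y^0_t|$ are
at most $2/(2\al-1)$. The shape of $Y^0_t$ converges in law to that of
$\hat Y$, so $m<\infty$ by Fatou's lemma.

Let $\mu$ be the invariant law of the shape chain. By invariance, the law of
the shape of $Y^A_t$ is bounded by $\mu(\cdot)/\mu(A)$ for all $t$. This gives
the uniform integrability. It follows that $\E|Y^A_t|\to m$ and
$\E[Gc(Y^A_t)]\to v$. The variables $|Y^{01}_t|\leq|Y^0_t|+|Y^1_t|$ are also
uniformly integrable, and they tend to zero a.s.\ since $\rho=0$. Letting
$t\to\infty$ in Proposition~\ref{P:number}, we obtain $(2\al-1)m=v$ and the
bounds on $v$.\qed

To finish the proof of Theorem~\ref{T:number}~(b), we must show that $v$ is
the speed of the cluster. This is contained in Theorem~\ref{T:web}, which we
prove with $v$ as in Lemma~\ref{L:strong}.

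\section{The subcritical phase}\label{S:sub}

Throughout this section, $\al>1/2$.

\subsection{A bound on the survival probability}

We use the harmonic function introduced by Swart \cite{Sw13}. For finite $x$,
put
\[
h(x):=\E[w(\hat Y,x)].
\]
By Lemmas~\ref{L:dual}~(c) and \ref{L:strong}, we have
$h(x)=\lim_{s\to\infty}\E|X^x_s|$ and $\sup_s\E|X^x_s|\leq C|x|$. By the Markov
property and dominated convergence, $h(X^x_t)$ is a nonnegative martingale. Its
jumps are bounded by $m$, and $h(\{0\})=m$. The next lemma shows that it keeps
moving as long as the process is alive.

\begin{lemma}\label{L:move}{\bf[Fluctuations of the harmonic function]}\\
There is a $\de>0$ such that $\P[|h(X^x_1)-h(x)|\geq1/2]\geq\de$ for all finite
nonempty $x$.
\end{lemma}
{\bf Proof} Let $I=\{r+1,\ldots,r+K\}$, let $x'\subset(-\infty,r]$ be finite,
and let $A$ be odd with diameter $D$. There are $(K-D)^+$ translates of $A$
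contained in $-I$. Each of them counts in $w(A,x'\cup I)$ but not in $w(A,x')$.
At most $(2D)\wedge(K|A|)$ other translates meet $-I$. Hence, with
$D=\diam\hat Y$,
\[
h(x'\cup I)-h(x')\geq\E\big[(K-D)^+-(2D)\wedge(K|\hat Y|)\big].
\]
After division by $K$, the right-hand side tends to one as $K\to\infty$, by
dominated convergence. We fix $K$ such that the right-hand side is at least
one.

Now let $r:=\max x$. Say that a mark {\em targets} $j$ if it is a hop mark at
$j-1$ or a branch mark at $j-2$. The marks that target different sites form
independent Poisson processes with rate one. The set
$X':=X^x_1\cap(-\infty,r]$ is determined by the marks that target
$(-\infty,r]$. Consider the following events for the time interval $[0,1]$.
\begin{itemize}
\item[$E$:] No mark targets $r$.
\item[$E_0$:] No mark targets $r+1$ or $r+2$.
\item[$E_1$:] Each site of $I$ is targeted by exactly one mark. These are hop
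marks, and they occur in order from left to right. No mark targets $r+K+1$ or
$r+K+2$.
\end{itemize}
On $E\cap E_0$ we have $X^x_1=X'$, and on $E\cap E_1$ we have
$X^x_1=X'\cup I$. At least one of $h(X')$ and $h(X'\cup I)$ differs from $h(x)$
by $1/2$ or more. Each of $E_0$ and $E_1$ is independent of the pair $(E,X')$.
So the claim holds with $\de:=e^{-1}(\P[E_0]\wedge\P[E_1])$.\qed

\begin{proposition}\label{P:upper}{\bf[Diffusive upper bound]}\\
One has $\rho_t\leq Ct^{-1/2}$ for all $t>0$.
\end{proposition}
{\bf Proof} Let $X=X^{\{0\}}$ and $\ell\geq m$. Let $H_t$ be the martingale
$h(X_t)$, stopped when it first reaches $[\ell+1,\infty)$. Then
$0\leq H_t\leq\ell+1+m$, so $\E H_n^2\leq m(\ell+1+m)$.

For an integer $k<n$, consider the event that $X_k\neq\emptyset$ and
$\sup_{s\leq k}h(X_s)\leq\ell$. By the maximal inequality, it has probability
at least $\rho_n-m/\ell$. On this event, either $H_{k+1}-H_k\geq1$ or
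$H_{k+1}-H_k=h(X_{k+1})-h(X_k)$. By Lemma~\ref{L:move} and the orthogonality of
martingale increments,
\[
\frac{\de n}{4}\Big(\rho_n-\frac m\ell\Big)\leq\E H_n^2\leq m(\ell+1+m).
\]
For large $n$, we take $\ell=\sqrt n$. The claim follows since $\rho_t$ is
nonincreasing and at most one.\qed

\subsection{Convergence to the Brownian web}

We first correct the centre of a cluster so that it has constant drift.

\begin{lemma}\label{L:corr}{\bf[Corrected centre]}\\
There is a function $\phi$ on odd sets such that $\phi(\{0\})=0$ and
\[
\phi(A+1)=\phi(A)+1,\qquad|\phi(A)-\phi(B)|\leq Cd(A,B),\qquad G\phi=v .
\]
\end{lemma}
{\bf Proof} Put $\phi_t(A):=\E[c(Y^A_t)]-\E[c(Y^0_t)]$. Then
$\phi_t(\{0\})=0$ and $\phi_t(A+1)=\phi_t(A)+1$. By (\ref{cflip}) and
Lemmas~\ref{L:dual}~(d) and \ref{L:strong}, we have
$|\phi_t(A)-\phi_t(B)|\leq Cd(A,B)$, uniformly in $t$. So $\phi_t$ converges
pointwise to some $\phi$ along a sequence of times tending to infinity.
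Moreover, $G\phi_t(A)=\E[Gc(Y^A_t)]\to v$. Since $G\phi_t(A)$ involves only
finitely many values of $\phi_t$, we get $G\phi=v$.\qed

Each transition in (\ref{dyn}) moves a set over $d$-distance one. Therefore
$\phi(Y^A_t)-vt$ is a square integrable martingale with bounded jumps. Its
predictable quadratic variation is $\int_0^t\Gamma(Y^A_s)\,\di s$, where
$\Gamma:=G(\phi^2)-2\phi G\phi$. The function $\Gamma$ depends only on the
shape, and $0\leq\Gamma(A)\leq C|A|$. We define
\[
\sigma^2:=\E[\Gamma(\hat Y)].
\]
This is finite since $m<\infty$, and positive since $\Gamma(\{0\})\geq\al$. We
also put $R(A):=\max_{a\in A}|a-\phi(A)|$, which again depends only on the
shape.\medskip

\noi
{\bf Proof of Theorem~\ref{T:web}} Set
\[
B^N_k(t):=\frac{\phi(Y^{N,k}_{Nt})-vNt}{\sigma\sqrt N}\qquad(t\geq s^N_k/N),
\]
and let $B^N_k$ be constant before time $s^N_k/N$. These are martingales in the
filtration of the marks, with jumps of size $O(N^{-1/2})$. By the ergodic
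theorem for the shape chain, $\langle B^N_k\rangle_t\to(t-s_k)^+$ in $L^1$.
Martingales with uniformly vanishing jumps, whose brackets converge to a
continuous deterministic function, converge to the Gaussian martingale with
that bracket \cite[Theorem~7.1.4]{EK86}. So $B^N_k$ converges to a Brownian
motion started from $z_k$. For fixed $t>s_k$, the variables $R(Y^{N,k}_{Nt})$
are tight. It therefore suffices to identify the joint limit of the $B^N_k$ and
of the indicators in the theorem.

The variation of $\langle B^N_k,B^N_l\rangle$ over an interval is at most the
sum of the increments of the two brackets. So the paths and their covariations
are jointly tight, with continuous limits. Pass to a subsequence along which
they converge, together with the indicators at a countable dense set of times
that contains the given ones. Call the limits $B_k$, $V_{kl}$, and $I_{kl}(t)$.
The second moments of $B^N_k(t)$ converge to those of $B_k(t)$, which gives
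uniform integrability of the squares. Hence the $B_k$ are continuous
martingales in a common filtration, with covariations $V_{kl}$.

We claim that $V_{kl}$ is constant on intervals where $B_k\neq B_l$. A mark
changes two clusters $A$ and $A'$ at the same time only if it lies at a site of
$A\cap A'$. If $|\phi(A)-\phi(A')|>2K$ and the sets intersect, then $R(A)>K$ or
$R(A')>K$. So when $|\phi(A)-\phi(A')|>2K$, the rate of covariation of the
unscaled martingales is, in absolute value, at most
\[
C\big(|A|1_{\{R(A)>K\}}+|A'|1_{\{R(A')>K\}}\big).
\]
By Lemma~\ref{L:strong} and the tightness of the shapes, the expectation of
this bound tends to zero as $K\to\infty$, uniformly in time. Thus, for each
$\eps>0$ and $T<\infty$, the expected variation of
$\langle B^N_k,B^N_l\rangle$ on $\{t\leq T:|B^N_k(t)-B^N_l(t)|>\eps\}$ tends to
zero. This proves the claim.

Next we show that paths coalesce when they meet. Fix a time $t$ from our dense
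set, numbers $\eps,\theta>0$, and a finite set
${\cal T}\subset(s_k\vee s_l,t-\theta]$. Note that
\[
d(A,A')\leq\diam(A\cup A')\leq|\phi(A)-\phi(A')|+2R(A)+2R(A').
\]
Apply the Markov property at the first $u\in{\cal T}$ with
$|B^N_k(u)-B^N_l(u)|<\eps$. Outside an event of vanishing probability, the two
clusters are then at $d$-distance at most $2\eps\sigma\sqrt N$. By
Lemma~\ref{L:dual}~(d) and Proposition~\ref{P:upper}, they still differ at time
$Nt$ with conditional probability at most $C\eps/\sqrt\theta$. Hence
\[
\P\big[\,|B_k(u)-B_l(u)|<\eps\text{ for some }u\in{\cal T},\
I_{kl}(t)=0\,\big]\leq C\eps/\sqrt\theta .
\]
We let ${\cal T}$ increase to a dense set, then $\eps\downarrow0$, and then
$\theta\downarrow0$. It follows that a.s.\ $I_{kl}(t)=1$ if $B_k$ and $B_l$
meet during $[s_k\vee s_l,t)$. Conversely, $I_{kl}(t)=1$ implies
$B_k(t)=B_l(t)$.

We have shown that the $B_k$ are Brownian motions in a common filtration, which
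have zero covariation until they meet and coincide afterwards. By L\'evy's
characterization, applied between successive starting and meeting times, they
are coalescing Brownian motions. A.s.\ no two of them first meet at a given
time $t>s_k\vee s_l$, so $I_{kl}(t)=1_{\{B_k(t)=B_l(t)\}}$. This identifies the
limit.\qed

\subsection{Asymptotics of the density}

We use Proposition~\ref{P:upper} to reduce an infinite system to finitely many
particles, and then apply Theorem~\ref{T:web}. The idea of restarting at a
positive macroscopic time is taken from Newman, Ravishankar and Sun
\cite{NRS05}.\medskip

\noi
{\bf Proof of Theorem~\ref{T:decay}} Start $Y$ in product measure with density
$1/2$. By Lemma~\ref{L:dual}~(b), $Y_t$ has density $\rho_t/2$. Define random
measures on $\R$ by
\[
U^N:=\sum_{j\in Y_N}\de_{(j-vN)/(\sigma\sqrt N)},\qquad
Z^N:=\sum_{j\in Y_{2N}}\de_{(j-2vN)/(\sigma\sqrt N)} .
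\]
By Proposition~\ref{P:upper}, their intensities are bounded. Pass to a
subsequence along which $U^N$ converges in law to a stationary point process
$U$ with finite intensity, possibly with multiple points. Start coalescing
Brownian motions from the points of $U$, counted with multiplicity. Let $\Pi$
be the set of positions occupied by an odd number of them after one unit of
time. Then $\Pi$ is a stationary simple point process with some finite
intensity $\lambda$. We claim that for each bounded interval $I$,
\begin{equation}\label{claim}
\E[Z^N(I)]\to m\lambda|I|
\qquad\text{and}\qquad
\P[Z^N(I)\text{ is odd}]\to\P[\Pi(I)\text{ is odd}].
\end{equation}

By (\ref{lin}), $Y_{2N}$ is the symmetric difference of the clusters grown from
the particles of $Y_N$. Suppose first that there are a fixed finite number of
such particles, with deterministic and converging rescaled positions. By
Theorem~\ref{T:web}, with probability tending to one, any two clusters are
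equal or disjoint, and each lies entirely inside or outside $I$ after
rescaling. Then $Z^N(I)$ is the sum of the sizes of those clusters in $I$ that
occur with odd multiplicity. These sizes are odd and uniformly integrable.
Which clusters contribute is determined, up to an event of vanishing
probability, by the history up to time $2N-\sqrt N$. Given that history, the
shape of each cluster at time $2N$ converges in law to that of $\hat Y$, by the
ergodicity of the shape chain. So in this case the mean of $Z^N(I)$ tends to
$m\E[\Pi(I)]$, and its parity converges in law to that of $\Pi(I)$.

The general case follows by conditioning on $Y_N$, using Skorohod's
representation and two truncations. First, let $I\subset[-K/2,K/2]$. The
clusters grown from points of $U^N$ outside $[-K,K]$ put an expected number of
particles in $I$ that is at most
\[
C\sqrt N\rho_N\,
\E\big|\{j\in Y^0_N:|j-vN|\geq K\sigma\sqrt N/2\}\big| .
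\]
The limit superior of this expression as $N\to\infty$ tends to zero as
$K\to\infty$, by Proposition~\ref{P:upper}, Theorem~\ref{T:web}, and uniform
integrability. The corresponding error for $\Pi$ also tends to zero, since $U$
has finite intensity. Second, the event $U^N([-K,K])>n$ has probability at most
$CK/n$. By Lemma~\ref{L:dual}~(a), the process started at time $N$ from any
configuration has, at time $2N$, at most $C\sqrt N\rho_N\leq C$ particles in
$I$ on average. So this event contributes at most $CK/n$ to the mean. Letting
$n\to\infty$ and then $K\to\infty$ proves (\ref{claim}).

It remains to compute $\lambda$. By Lemma~\ref{L:dual}~(b), an interval of $k$
sites contains an odd number of points of $Y_{2N}$ with probability
$\frac12\P[Y^0_{2N}\neq Y^k_{2N}]$. By (\ref{claim}) and Theorem~\ref{T:web},
\[
\P\big[\Pi([0,\eps])\text{ is odd}\big]
=\tfrac12\P\big[\pi_{(0,0)}(2)\neq\pi_{(\eps,0)}(2)\big]
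\sim\frac{\eps}{2\sqrt{2\pi}}\qquad(\eps\downarrow0).
\]
A stationary simple point process with finite intensity $\lambda$ has exactly
one point in $[0,\eps]$ with probability $\lambda\eps+o(\eps)$, and more than
one with probability $o(\eps)$ \cite[Section~3.3]{DV03}. Hence
$\lambda=1/(2\sqrt{2\pi})$, whatever the subsequence. Now (\ref{claim}) says
that
\[
\tfrac12\sigma\sqrt N\,\rho_{2N}\longrightarrow\frac{m}{2\sqrt{2\pi}} .
\]
Since $\rho_t$ is monotone, this is the first formula in (\ref{decay}). By
(\ref{balance}) and (\ref{exact}), we have
$\chi_t/\chi-1=\ab\rho_t/(2\al-1)$. The second formula therefore follows from
the first and (\ref{mean}).\qed

\end{document}
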